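\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Div}{div}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

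\title{Divisorial algebras and flips in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an excellent normal local domain of mixed characteristic with perfect residue field, whose completion is BCM-regular for some boundary. We prove that all multi-section rings of Weil divisors over $R$ are finitely generated, the anti-canonical algebra among them. Consequently flips exist over such singularities, in every dimension and every residue characteristic. We also obtain finite generation for pure subrings of regular rings, and for projective schemes with BCM-regular cones.
\end{abstract}
\maketitle

\section{Introduction}

Let $X=\Spec R$ be a normal scheme on which $K_X$ is not $\bQ$-Cartier. There are two ways to bring $X$ within reach of the $\bQ$-Gorenstein theory. The first is to add a boundary. In characteristic $p>0$, Schwede \cite{Sch11} proved that the big test ideal of $R$ is the sum of the test ideals of the pairs $(R,\Delta)$ with $K_X+\Delta$ $\bQ$-Cartier; see \cite{Aji26} for recent work on using one boundary. In particular, a strongly $F$-regular local ring remains strongly $F$-regular for a suitable such $\Delta$; see also \cite{SS10}.

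The second way involves no choices. One replaces $X$ by the small modification on which $-K_X$ is relatively ample. For a Weil divisor $D$, a small projective modification making $D$ relatively ample exists exactly when $\bigoplus_{m\geq 0}R(mD)$ is finitely generated. The case $D=-K_X$ carries much of the $\bQ$-Gorenstein theory of test ideals over to $X$ \cite{CEMS18}. The case $D=K_X$ is the problem of the existence of flips.

For klt singularities in characteristic zero, all these algebras are finitely generated by \cite{BCHM10}. For strongly $F$-regular rings, finite generation was conjectured in \cite[Conjecture 1.4]{AHP} and \cite{DST}, with evidence from monoid algebras \cite{DST} and from threefolds with $p>5$ \cite{HX15,Bir16}. In mixed characteristic, the corresponding class is that of the BCM-regular pairs of Ma and Schwede \cite{MS21}. There flips have been constructed in dimension three, for $p>5$ or in semistable families \cite{BMP23,TY23}, and in some cases in dimension four \cite{HW23}. These constructions proceed by induction on the dimension. Our main result holds in every dimension and for every $p$.

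\medskip\noindent
{\bf Corollary \ref{CorMain}.} {\it Let $R$ be an excellent normal local domain with perfect residue field of characteristic $p>0$. Assume that $(\widehat R,\Delta)$ is BCM-regular for some $\Delta$. Then for all Weil divisors $D_1,\dots,D_r$ on $\Spec R$, the $R$-algebra
\[
\bigoplus_{u\in\bZ^r}R(u_1D_1+\dots+u_rD_r)
\]
is finitely generated.}
\medskip

It follows that flips exist over a base with these singularities (Corollary \ref{CorFlips}). On a projective scheme whose cone has such a singularity, all multi-section rings are finitely generated and nef divisors are semiample (Corollary \ref{CorGlobal}). The following consequence mentions neither boundaries nor residue fields.

\medskip\noindent
{\bf Corollary \ref{CorPure}.} {\it Let $R$ be an excellent normal local domain of residue characteristic $p>0$ that admits a pure local homomorphism to a regular local ring. Then the conclusion of Corollary \ref{CorMain} holds for $R$.}
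\medskip

Our concern is mixed characteristic, although the proofs allow $p=0$ in $R$. Note that the mixed characteristic statement is not a formal consequence of one about strongly $F$-regular rings. The ring $R/pR$ need not be reduced, and even when it is strongly $F$-regular, $R(mD)/pR(mD)$ need not be reflexive. We do not treat klt singularities that fail to be BCM-regular.

Here is the idea of the proof. If finite generation fails, there is an element $g$ of large degree with a pole along an arc on which all elements of smaller degree are regular. A count of lengths produces a polynomial in $g$, with coefficients depending on the parameter $t$ of the arc, that vanishes to high order along the arc and has a single term modulo $t$. We attach a test ideal to this polynomial. BCM-regularity shows that the test ideal has an element congruent to $g$ modulo $t$. Estimates of Brian\c{c}on--Skoda type show that this element vanishes along the arc, and also that its other terms cannot cancel the pole of $g$.

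Several ingredients come from elsewhere. Creating a high multiplicity at a moving point and then specializing is the method of Angehrn and Siu \cite{AS95}. Test ideals built from Andr\'e's flatness lemma were introduced in \cite{MS18}. Proposition \ref{PropUniform} uses a construction of Gabber, in the manner of \cite{CLM}. The reduction to the special fiber adapts the proof of the Mori--Nishimura theorem \cite[Theorem 12.7]{Mat86}, and the descent to pure subrings follows Zhuang \cite{Zhu24}.

The last section gives examples, explains how the existence of klt flips in characteristic zero is recovered, and poses two questions.

\section{Preliminaries and notation}

Local rings are Noetherian of residue characteristic $p>0$. For a domain $R$, we write $R^+$ for its integral closure in an algebraic closure of $\Frac R$. We use multi-index notation, with $|u|=\sum u_j$, $\one=(1,\dots,1)$ and $u\cdot D=\sum u_jD_j$. If $R$ is normal, then $R(D)=H^0(\Spec R,\cO(D))$, and $\ord_Q$ is the valuation of a height one prime $Q$.

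Let $A$ be a Noetherian ring, $\widehat A$ its completion at a maximal ideal, $E$ the injective hull of the residue field, and $\eta$ a generator of the socle of $E$. For any $A$-module $M$ we have $\Hom_A(M,\widehat A)=\Hom_A(M\otimes_AE,E)$. Hence, for $x\in M$,
\begin{equation}\label{EqnMatlis}
\text{some $A$-linear map $M\to\widehat A$ sends $x$ to $1$}\iff x\otimes\eta\neq0\text{ in }M\otimes_AE.
\end{equation}

\begin{definition}
A normal Noetherian domain $R$ has \emph{finitely generated divisorial algebras} if $\bigoplus_{u\in\bN^r}R(u\cdot D)$ is a finitely generated $R$-algebra for all Weil divisors $D_1,\dots,D_r$.
\end{definition}

We will use that the degree zero part of a finitely generated $\bZ^r$-graded algebra is finitely generated, by Gordan's lemma.

\begin{lemma}\label{LemFormal}
Let $R$ be a normal Noetherian domain.
\begin{itemize}
\item[(i)] Suppose that $R$ has finitely generated divisorial algebras. If $D_1,\dots,D_r$ are Weil divisors on a non-empty open set $U\subseteq\Spec R$, then $\bigoplus_uH^0(U,\cO(u\cdot D))$ is finitely generated over $R$, whether $u$ runs over $\bN^r$ or $\bZ^r$.
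\item[(ii)] Suppose that $R$ is excellent and local, and that $R\to R'$ is a pure local map to a complete normal local domain. If $R'$ has finitely generated divisorial algebras, so does $R$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), extend the $D_j$ to $\Spec R$ and let $G$ be the sum of the prime divisors that miss $U$. Then $H^0(U,\cO(D))=\bigcup_mR(D+mG)$. So our algebra is a quotient of the divisorial algebra of the list $(D_j,G)$, respectively $(D_j,-D_j,G)$.

For (ii), the completion $\widehat R$ is a normal domain, divisorial algebras commute with completion, and finite generation descends along faithfully flat maps. We may therefore assume that $R$ is complete, and then $R\to R'$ splits by \eqref{EqnMatlis}. Let $U$ be the regular locus of $R$ and $U'$ its preimage in $\Spec R'$. The ring $S=\bigoplus_{u\in\bN^r}H^0(U,\cO(u\cdot D))$ is an $S$-module summand of $\bigoplus_{u\in\bN^r}H^0(U,\cO(u\cdot D)\otimes_RR')$. The latter is the algebra of the pulled back divisors on $U'$, so it is Noetherian by (i). Thus $S$ is Noetherian. It is graded by $|u|$ with $S_0=R$, so it is finitely generated.
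\end{proof}

We need the following facts on perfectoid rings, in the sense of \cite[Section 3]{BMS18}.
\begin{itemize}
\item[(P1)] Perfect rings of characteristic $p$ are perfectoid. So is a $p$-complete, $p$-torsion free ring $B$ containing $p^{1/p}$ for which the Frobenius $B/p^{1/p}\to B/p$ is bijective.
\item[(P2)] Perfectoid rings are stable under products, $p$-completed localizations, and completion along finitely generated ideals containing $p$ \cite[Section 2.1]{CS24}.
\item[(P3)] The tilt $B^\flat$ is a perfect ring whose elements are the compatible systems of $p$-power roots in $B$. The map $a\mapsto a^\sharp$ to $B$ is multiplicative, and additive modulo $p$. If $(p^\flat)^\sharp=p$, then $B=W(B^\flat)/(p-[p^\flat])$ and $B/p=B^\flat/p^\flat$. Let $B^\flat\to V$ be a map to a complete perfect valuation ring of rank one, whose valuation satisfies $\nu(p^\flat)>0$. Untilting $V$ gives a valuation $\nu^\sharp:B\to[0,\infty]$ with $\nu^\sharp(a^\sharp)=\nu(a)$ \cite[Sections 2.1 and 2.2]{CS24}.
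\item[(P4)] (Andr\'e's flatness lemma \cite{And18}, \cite[Theorem 7.14]{BS22}.) Every perfectoid ring $B_1$ maps to a perfectoid ring $B$ in which all monic polynomials have roots, with $B_1/p^N\to B/p^N$ faithfully flat for all $N$.
\end{itemize}

Finally we recall BCM-regularity. Let $(R,\fm)$ be a complete normal local domain of dimension $d$. An $R$-algebra $B$ is \emph{big Cohen--Macaulay} if every system of parameters of $R$ is a regular sequence on $B$ and $B\neq\fm B$. Perfectoid big Cohen--Macaulay $R^+$-algebras exist \cite{HH92,And20}. Let $\Delta\geq0$ be a $\bQ$-divisor with $m(K_R+\Delta)=\Div(\varphi)$ for some $m>0$. For $w\in R(K_R)$ we have $w^m\varphi\in R$, so multiplication by $\varphi^{1/m}$ maps $R(K_R)$ into $R^+$. For every $R^+$-algebra $B$ this gives maps
\begin{equation}\label{EqnBCM}
E=H^d_\fm(R(K_R))\longrightarrow B\otimes_RE\longrightarrow H^d_\fm(B),
\end{equation}
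the second of which is $B$-linear.

\begin{definition}[\cite{MS21,MST22}]
The pair $(R,\Delta)$ is \emph{BCM-regular} if the composition \eqref{EqnBCM} is injective for every perfectoid big Cohen--Macaulay $R^+$-algebra $B$. In the notation of those papers, this says that $\tau_B(R,\Delta)=R$ for all such $B$.
\end{definition}

\section{Uniformly $+$-regular rings}

In this section we isolate the one consequence of BCM-regularity that we use. It makes no reference to the canonical divisor.

\begin{definition}\label{DefUniform}
A complete normal local domain $(R,\fm)$ is \emph{uniformly $+$-regular} if, for every real valuation $v$ of $\Frac R$ that is non-negative on $R$ and positive on $\fm$, there is a $\delta>0$ with the following property. Whenever $c\in R^+$ satisfies $c^n\in R$ and $v(c^n)\leq\delta n$ for some $n>0$, there is an $R$-linear map $R^+\to R$ sending $c$ to $1$.
\end{definition}

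\begin{proposition}\label{PropUniform}
If $(R,\Delta)$ is BCM-regular, then $R$ is uniformly $+$-regular.
\end{proposition}
\begin{proof}
Fix $v$ and a perfectoid big Cohen--Macaulay $R^+$-algebra $B$. Write the socle generator of $E$ as $\eta=[w/(x_1\cdots x_d)]$, where $x_1,\dots,x_d$ is a system of parameters, and put $u=\varphi^{1/m}w\in R^+$. BCM-regularity says that $u\notin(x_1,\dots,x_d)B'$ for every perfectoid big Cohen--Macaulay $R^+$-algebra $B'$. By \eqref{EqnMatlis} and \eqref{EqnBCM}, the map $R\to B$ splits, and any $c\in R^+$ with $cu\notin(x_1,\dots,x_d)B$ is sent to $1$ by some $R$-linear map $R^+\to R$.

If no $\delta$ exists, there are therefore $c_i\in R^+$ with
\[
c_i^{n_i}=f_i\in R,\qquad v(f_i)/n_i\to0,\qquad c_iu\in(x_1,\dots,x_d)B.
\]
Put $c=(c_i)\in\prod_iB$ and $C=(\prod_iB)[1/c]$, an $R^+$-algebra by the diagonal map. Then $u\in(x_1,\dots,x_d)C$, and each $x_j$ is a non-zerodivisor on $C/(x_1,\dots,x_{j-1})C$.

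We claim that $C\neq\fm C$. Otherwise there is a $k$ with $c_i^k\in\fm B$ for all $i$. Then $f_i^k\in\fm^{n_i}B\cap R=\fm^{n_i}$, so $kv(f_i)\geq n_iv(\fm)$, which is false for large $i$.

The $\fm$-adic completion $B'$ of $C$ is thus big Cohen--Macaulay \cite[Corollary 8.5.3]{BH93}, and it is perfectoid by (P2). Since $u\in(x_1,\dots,x_d)B'$, we have a contradiction.
\end{proof}

\begin{lemma}\label{LemResidue}
Let $(R,\Delta)$ be BCM-regular, let $R_1$ be the completion of a strict henselization of $R$, and let $\Delta_1$ be the pullback of $\Delta$. Then $(R_1,\Delta_1)$ is BCM-regular.
\end{lemma}
\begin{proof}
By excellence $R_1$ is a normal domain. It is flat over $R$ with maximal ideal $\fm R_1$. So its canonical module is $R(K_R)\otimes_RR_1$, and $\eta\otimes1$ generates the socle of $E\otimes_RR_1$. Choose an embedding $R^+\subseteq R_1^+$. A perfectoid big Cohen--Macaulay $R_1^+$-algebra $B$ is then one for $R$ as well, so $\eta\otimes1$ has non-zero image in $H^d_\fm(B)$.
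\end{proof}

\section{Test ideals of auxiliary polynomials}

In this section we attach an ideal to a polynomial over $R$, and bound it from above and from below. Both bounds come from the next lemma, a weighted Brian\c{c}on--Skoda statement; compare \cite{HM21}.

\begin{lemma}\label{LemSkoda}
Let $B$ be a perfectoid ring in which all monic polynomials have roots. Fix $\xi_1,\dots,\xi_m\in B$ with compatible $p$-power roots, weights $\lambda\in\bQ_{>0}^m$, and $\theta>0$. Suppose that $x\in B$ satisfies
\[
x^q\in(\xi^a:\ a\in\bN^m,\ \lambda\cdot a\geq q\theta)
\]
for some integer $q>0$. Then for all $\theta'<\theta$ and $N>0$,
\[
x\in p^NB+(\xi^a:\ a\in\bZ[1/p]_{\geq0}^m,\ \lambda\cdot a\geq\theta').
\]
\end{lemma}
\begin{proof}
Choose positive rational numbers with $\theta'<\theta_2<\theta_1<\theta$. Put $\xi_0=p$, and give it a rational weight $\lambda_0>0$ with $N\lambda_0\leq\theta_2-\theta'$. Choosing roots of $x$ and $p$, we obtain $x^\flat,\xi_0^\flat,\dots,\xi_m^\flat\in B^\flat$. Take $L>0$ such that $L/\theta_1$ and all $L/\lambda_i$ are integers, and let $I\subseteq B^\flat$ be generated by the elements $(\xi_i^\flat)^{L/\lambda_i}$ for $0\leq i\leq m$.

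We claim that $(x^\flat)^{L/\theta_1}$ is integral over $I$. If not, the valuative criterion gives a map from $B^\flat$ to a valuation ring $V_0$ of one of its residue fields with $(x^\flat)^{L/\theta_1}\notin IV_0$. The ring $V_0$ is perfect, and $IV_0=\zeta V_0$ for a non-unit $\zeta$.

Suppose $\zeta=0$. Then we have a ring map $B\to B^\flat/p^\flat\to V_0$ killing every $\xi_i$. It kills $x^q$ by hypothesis, so $x^\flat$ maps to zero, which is impossible.

So $\zeta\neq0$. Divide $V_0$ by $\bigcap_j\zeta^jV_0$, localize at the radical of $\zeta$, and complete. We obtain a rank one valuation $\nu$ with
\[
0<\nu(\zeta)<\infty,\qquad \nu(x^\flat)\leq\theta_1\nu(\zeta)/L,\qquad \nu(\xi_i^\flat)\geq\lambda_i\nu(\zeta)/L.
\]
In particular $\nu(p^\flat)>0$. Applying the valuation $\nu^\sharp$ of (P3) to the hypothesis gives $\nu(x^\flat)\geq\theta\nu(\zeta)/L$. This contradiction proves the claim.

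By the claim there is a $j_0$ with $(x^\flat)^{jL/\theta_1}\in I^{j-j_0}$ for all $j\geq j_0$. Take $j=\lfloor\theta_1p^e/L\rfloor$ with $e\gg0$. Then $(x^\flat)^{p^e}$ lies in an ideal generated by monomials in the $\xi_i^\flat$ of weight $L(j-j_0)\geq\theta_2p^e$. Since $B^\flat$ is perfect, $x^\flat$ is a finite sum $\sum_lb_l$, where each $b_l$ is a multiple of a fractional monomial of weight at least $\theta_2$. As $\sharp$ is additive modulo $p$,
\[
x\equiv\Big(\sum_l(b_l^{1/p^N})^\sharp\Big)^{p^N}\pmod{p^N}.
\]
Each term in the expansion of the right side is a multiple of a fractional monomial in $\xi_0,\dots,\xi_m$ of weight at least $\theta_2$. Either the exponent of $\xi_0=p$ in this monomial is at least $N$, or the remaining factors have weight at least $\theta'$.
\end{proof}

For the rest of this section, $R$ is a complete normal local domain. We take variables $t$, $T=(T_1,\dots,T_r)$ and $s=(s_1,\dots,s_r)$, and put
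\[
A=R[t,T,s],\qquad \widehat A=R[[t,T,s]],\qquad A_\infty=R^+[t^{1/p^\infty},T^{1/p^\infty},s^{1/p^\infty}].
\]
The $p$-adic completion of $A_\infty$ is perfectoid by (P1). We fix an extension $B$ of it as in (P4).

\begin{definition}
Given $h\in A$ and a power $q$ of $p$, choose $x\in B$ with $x^q=h$ and set
\[
\tau(h^{1/q})=\{\Phi(x):\Phi\in\Hom_A(B,\widehat A)\}.
\]
This is an ideal of $\widehat A$, and it contains $\Phi(xB)$ for every $\Phi$. Its dependence on the choices of $B$ and $x$ will not matter.
\end{definition}

\begin{lemma}\label{LemUpper}
Let $c,\xi_1,\dots,\xi_m\in A$ and $\lambda\in\bQ_{>0}^m$. If $ch\in(\xi^a:\lambda\cdot a\geq q\theta)A$, then
\[
c\,\tau(h^{1/q})\subseteq(\xi^b:\ b\in\bN^m,\ \lambda\cdot(b+\one)\geq\theta)\widehat A.
\]
\end{lemma}
\begin{proof}
Call the right side $J$. We may assume $\theta>0$. Choose $\theta'<\theta$ so that no number $\lambda\cdot(b+\one)$ lies strictly between $\theta'$ and $\theta$. If $\lambda\cdot a\geq\theta'$, then $\lambda\cdot(\lfloor a\rfloor+\one)>\theta'$, so $\xi^{\lfloor a\rfloor}\in J$. Lemma \ref{LemSkoda}, applied to $cx$, now gives $c\Phi(x)\in J+p^N\widehat A$ for all $N$. We conclude by Krull's intersection theorem.
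\end{proof}

By a \emph{term} of an element of $\widehat A$ we mean a non-zero summand $fT^es^{e'}$, with $f\in R[[t]]$, in its expansion in $T$ and $s$. For a height one prime $Q$ of $R$, we let $\ord_Qf$ be the least order of a coefficient of $f$.

\begin{corollary}\label{CorWeights}
Fix $Q$ and weights $\lambda\in\bQ_{\geq0}$ and $\alpha,\beta\in\bQ_{\geq0}^r$. Give the term $fT^es^{e'}$ the weight $\lambda\ord_Qf+\alpha\cdot e+\beta\cdot e'$. If $h\neq0$ and every term of $h$ has weight at least $q\theta$, then every term of every element of $\tau(h^{1/q})$ has weight at least $\theta-\lambda-|\alpha|-|\beta|$.
\end{corollary}
\begin{proof}
Choose $\xi\in R$ with $\ord_Q\xi=1$. Choose $c\in R\setminus Q$ such that $cf$ is divisible by $\xi^{\ord_Qf}$ for each of the finitely many terms $fT^es^{e'}$ of $h$. Apply Lemma \ref{LemUpper} to those among $\xi,T_j,s_j$ that have positive weight, and note that multiplication by $c$ does not change weights.
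\end{proof}

The lower bound is a form of inversion of adjunction along $t=0$.

\begin{proposition}\label{PropLower}
Let $R$ be uniformly $+$-regular, with $v$ and $\delta$ as in Definition \ref{DefUniform}. Let $\mu=\gamma T^\sigma s^\sigma$, where $0\neq\gamma\in R$ and $\sigma\in\bN^r$. Suppose that
\[
h\equiv\mu^qf_0\,T^as^{q\one-a}\pmod t,
\]
where $f_0\in R$, $v(f_0)<\delta q$, and $0<a_j<q$ for all $j$. Then $\mu\in\tau(h^{1/q})+t\widehat A$.
\end{proposition}
\begin{proof}
Choose compatible $p$-power roots of $\gamma$ and $f_0$ in $R^+$, and put
\[
y=\mu f_0^{1/q}T^{a/q}s^{\one-a/q}\in A_\infty .
\]
Then $y^q\in(x^q,t)B$. For $\varepsilon=p^{-e}$ it follows that $(y^{1+\varepsilon})^{qp^e}\in(x^q,t)^{p^e+1}B$. Apply Lemma \ref{LemSkoda} to $y^{1+\varepsilon}$, with generators $x,t$ of weights $1,q$, and with $\theta=1+\varepsilon$ and $\theta'=1+\varepsilon/p$. Writing $\varepsilon'=\varepsilon/(pq)$, we get $y^{1+\varepsilon}\in(x,t^{\varepsilon'},p^N)B$. Hence
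\begin{equation}\label{EqnLower}
t^{1-\varepsilon'}y^{1+\varepsilon}\in(x,t,p^N)B\qquad\text{for all }N.
\end{equation}

The left side of \eqref{EqnLower} equals $\mu\omega$, where $\omega=cM$ and
\[
c=\gamma^\varepsilon f_0^{(1+\varepsilon)/q},\qquad M=t^{1-\varepsilon'}\,T^{\varepsilon\sigma+(1+\varepsilon)a/q}\,s^{\varepsilon\sigma+(1+\varepsilon)(\one-a/q)}.
\]
Take $e$ so large that every exponent in $M$ is less than $1$ and $\varepsilon v(\gamma)+(1+\varepsilon)v(f_0)/q\leq\delta$. Then some $R$-linear map $\psi:R^+\to R$ sends $c$ to $1$.

The ring $A_\infty$ is free over $R^+[t,T,s]$ on the monomials with exponents in $[0,1)$. Taking the coefficient of $M$ and then applying $\psi$ gives an $A$-linear map $A_\infty\to A$ that sends $\omega$ to $1$. So $\omega\otimes\eta\neq0$ in $A_\infty\otimes_AE$, where $E$ and $\eta$ now refer to $\widehat A$. Every element of $E$ is killed by a power of $p$, so $A_\infty\otimes_AE\to B\otimes_AE$ is injective by (P4). By \eqref{EqnMatlis} there is a $\Psi\in\Hom_A(B,\widehat A)$ with $\Psi(\omega)=1$.

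Applying $\Psi$ to \eqref{EqnLower} gives $\mu\in\tau(h^{1/q})+(t,p^N)\widehat A$ for all $N$. Krull's intersection theorem finishes the proof.
\end{proof}

\section{Proof of the main theorem}

All of our finite generation results are deduced from the following one.

\begin{theorem}\label{ThmMain}
A uniformly $+$-regular ring with algebraically closed residue field has finitely generated divisorial algebras.
\end{theorem}

We record its consequences first.

\begin{corollary}\label{CorMain}
Let $R$ be an excellent normal local domain with perfect residue field of characteristic $p>0$. Assume that $(\widehat R,\Delta)$ is BCM-regular for some $\Delta$. Then $\bigoplus_{u\in\bZ^r}R(u\cdot D)$ is finitely generated for all Weil divisors $D_1,\dots,D_r$.
\end{corollary}
\begin{proof}
The completed strict henselization of $\widehat R$ has algebraically closed residue field. It is uniformly $+$-regular by Lemma \ref{LemResidue} and Proposition \ref{PropUniform}. Apply Theorem \ref{ThmMain} and Lemma \ref{LemFormal}.
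\end{proof}

\begin{corollary}\label{CorPure}
Let $R$ be an excellent normal local domain of residue characteristic $p>0$ that admits a pure local homomorphism to a regular local ring. Then the conclusion of Corollary \ref{CorMain} holds for $R$.
\end{corollary}
\begin{proof}
After a faithfully flat extension, the regular ring is complete with algebraically closed residue field. Its big Cohen--Macaulay algebras are faithfully flat, so it is BCM-regular with $\Delta=0$. Apply Corollary \ref{CorMain} and Lemma \ref{LemFormal}.
\end{proof}

\begin{corollary}\label{CorFlips}
Let $Z$ be an excellent normal integral Noetherian scheme whose local rings at closed points satisfy the hypotheses of Corollary \ref{CorMain}. Then $\bigoplus_{m\geq0}\cO_Z(\lfloor mD\rfloor)$ is finitely generated for every $\bQ$-divisor $D$. In particular, if $X\to Z$ is a small projective birational morphism with $X$ normal, and $D_X$ is a relatively anti-ample $\bQ$-Cartier $\bQ$-divisor, then the $D_X$-flip exists.
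\end{corollary}
\begin{proof}
We may work near a closed point $z$ and replace $D$ by a multiple. By Corollary \ref{CorMain} we may thus assume that $D$ is integral and that the stalk of the algebra at $z$ is generated in degree one. Let $Y\to Z$ be the normalized blow-up of the fractional ideal $\cO_Z(D)$. Over $\Spec\cO_{Z,z}$ it is the $\Proj$ of this stalk, hence small by the proof of \cite[Lemma 6.2]{KM98}. So the images of the exceptional divisors miss $z$. Away from those images, our algebra is the section ring of the relatively ample sheaf $\cO_Z(D)\cO_Y$, and is finitely generated. Taking for $D$ the image of $D_X$, the $\Proj$ of the algebra is the flip.
\end{proof}

\begin{corollary}\label{CorGlobal}
Let $X$ be a normal integral scheme, projective over an excellent local ring $\Lambda=H^0(X,\cO_X)$. Let $H$ be an ample Cartier divisor, and let $\mathfrak M$ be the homogeneous maximal ideal of $R=\bigoplus_{m\geq0}H^0(X,mH)$. If $R_{\mathfrak M}$ satisfies the hypotheses of Corollary \ref{CorMain}, then:
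\begin{itemize}
\item[(i)] $\bigoplus_{u\in\bZ^r}H^0(X,u\cdot D)$ is finitely generated over $\Lambda$ for all Weil divisors $D_1,\dots,D_r$, and likewise with $\bN^r$ in place of $\bZ^r$;
\item[(ii)] every Cartier divisor that is nef over $\Lambda$ is semiample.
\end{itemize}
\end{corollary}
\begin{proof}
The open set $\Spec R\setminus V(R_+)$ is a $\mathbb G_m$-torsor over $X$. The algebra of the pulled back divisors on it is $\Sigma=\bigoplus_u\bigoplus_{m\in\bZ}H^0(X,u\cdot D+mH)$. By Lemma \ref{LemFormal}(i), finitely many homogeneous elements of $\Sigma$ generate $\Sigma\otimes_RR_{\mathfrak M}$ over $R_{\mathfrak M}$. They generate $\Sigma$ over $R$, because a graded $R$-module that vanishes at $\mathfrak M$ is zero. Taking the part with $m=0$ gives (i).

Let $L$ be nef and $x\in X$. Choose finitely many homogeneous generators of $\bigoplus_{a,b\geq0}H^0(X,aL+bH)$. The degrees of those not vanishing at $x$ span a closed cone. It contains $(j,1)$ for every $j\geq0$, since $jL+H$ is ample, so it contains $(1,0)$. Hence a section of a positive multiple of $L$ does not vanish at $x$, and (ii) follows by quasi-compactness.
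\end{proof}

We now fix notation for the proof of Theorem \ref{ThmMain}. Let $(R,\fm,\kappa)$ be as in the theorem, of dimension $d$. We may assume $d\geq2$. Put $\pi=p$ if $p\neq0$ in $R$, and otherwise let $\pi$ be any non-zero element of $\fm$. For distinct height one primes $Q_1,\dots,Q_r$ not containing $\pi$, define
\[
S=\bigoplus_{u\in\bN^r}S_uT^u\subseteq R[T],\qquad S_u=Q_1^{(u_1)}\cap\dots\cap Q_r^{(u_r)}.
\]
Elements of $S_uT^u$ are called \emph{homogeneous} of \emph{degree} $|u|$.

It suffices to show that every such $S$ is finitely generated. Indeed, by the approximation theorem for Krull domains, any Weil divisor is linearly equivalent to the negative of an effective divisor with no component in $V(\pi)$. So every divisorial algebra has the form $\bigoplus_{m\in\bN^l}S_{\rho(m)}$ for some $S$ and some linear map $\rho:\bN^l\to\bN^r$. This is the degree zero part of a $\bZ^r$-graded polynomial ring over $S$.

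Choose a complete regular local subring $R_0$, with residue field $\kappa$, over which $R$ is finite. Let $v$ be an extension to $\Frac R$ of the order valuation of $R_0$, and take $\delta$ from Definition \ref{DefUniform}. Choose $y_j\in Q_j^{(2)}$ outside all minimal primes of $\pi$, and write $(yT)^a=\prod_j(y_jT_j)^{a_j}$. Fix $\varepsilon>0$ with $r\varepsilon<1$ and $\varepsilon\sum_jv(y_j)<\delta/2$. Put $n=d+r$. Finally, fix a power $q$ of $p$ so large that $b=\lfloor\varepsilon q\rfloor$ satisfies
\begin{equation}\label{EqnCount}
q\,b^r\,\frac{(\delta q/2)^d}{d!}>\big((n+1)q\big)^n.
\end{equation}
This is possible because the left side grows like $q^{n+1}$. Note that $b\geq1$ and $rb<q$.

An \emph{arc} is a ring map $z:R[t,T]\to\kappa((t))$ with $z(t)=t$ and $z(R)\subseteq\kappa[[t]]$. It extends to $R[[t]][T]$, and we write $\nu_z=\ord_t\circ z$. We say that $f\in R[t,T]$ \emph{vanishes to order $m$ along $z$} if $cf\in(\ell_1,\dots,\ell_n)^m$ for some $c,\ell_1,\dots,\ell_n\in R[t,T]$ with $z(c)\neq0$ and all $z(\ell_i)=0$.

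Assuming that $S$ is not finitely generated, the argument runs as follows.
\begin{itemize}
\item[(i)] We find an arc along which $S$ has its first pole in a degree $k\geq q$.
\item[(ii)] We construct a polynomial in an element $g$ of degree $k$ that vanishes to high order along a similar arc, and has a single term modulo $t$.
\item[(iii)] We play the two bounds of Section 4 against each other.
\end{itemize}

\begin{proposition}\label{PropArc}
If $S$ is not finitely generated, there are an integer $k\geq q$ and an arc $z$ such that:
\begin{itemize}
\item[(a)] $\nu_z\geq0$ on the homogeneous elements of degree less than $k$, and $\nu_z<0$ on some homogeneous element of degree $k$;
\item[(b)] $z(R[t])=\kappa[[t]]$, and the localization of $R[t,T]$ at $\ker z$ is regular of dimension $n$.
\end{itemize}
\end{proposition}
\begin{proof}
For a minimal prime $P$ of $\pi$, let $S^P$ be the image of $S$ in $(R/P)[T]$. We first show that some $S^P$ is not finitely generated. Suppose that they all are. Put $\mathfrak P_i=S\cap P^{(i)}R[T]$. Choose $\xi\in\Frac R$ with $\ord_P\xi=-1$ and no other poles. Multiplication by $\xi^i$ embeds $\mathfrak P_i/\mathfrak P_{i+1}$ in $S/\mathfrak P_1=S^P$, so each $S/\mathfrak P_i$ is a Noetherian $S$-module. As $\pi\notin Q_j$ for all $j$, the ideal $\pi S$ is the intersection, over all $P$, of the ideals $\mathfrak P_{\ord_P\pi}$. Hence $S/\pi S$ is Noetherian, and so finitely generated over $R$. Nakayama's lemma in each degree shows that $S$ is finitely generated, a contradiction.

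Fix $P$ such that $S^P$ is not finitely generated. Let $C_k\subseteq S^P$ be the $R/P$-subalgebra generated in degrees less than $k$. For $k\geq2$ it contains the $y_jT_j$, so it has the same fraction field as $S^P$. The normalization of $C_q$ is finite over $C_q$, so $S^P$ is not integral over $C_q$. By transitivity of integrality, there are $k\geq q$ and a homogeneous $g\in S^P$ of degree $k$ that is not integral over $C_k$.

Then $g^{-1}$ is not a unit of the graded ring $C=C_k[g^{-1}]$. So $C/g^{-1}C$ is a non-zero graded quotient of $C_k$, and $\mathfrak n=(\fm,(C_k)_+,g^{-1})$ is a maximal ideal of $C$ with residue field $\kappa$. Choose $c\in\fm\setminus P$, divisible by all the $y_j$, with $R_c$ regular. Choose a one-dimensional quotient domain of $\widehat{C_{\mathfrak n}}$ in which $c\neq0$. Its normalization has characteristic $p$ and residue field $\kappa$, so it is $\kappa[[t]]$. Since $(R/P)[T]\subseteq C_c$, the map $C\to\kappa[[t]]$ defines an arc $z$. It satisfies (a), because $z(C_k)\subseteq\kappa[[t]]$ and $g^{-1}\in\mathfrak n$.

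The ring $R$ is complete and $0\neq z(c)\in t\kappa[[t]]$. So finitely many powers of $t$ generate $\kappa[[t]]$ as an $R$-module. Thus $z(R[t])=\kappa[[t]]$, and $\mathfrak q=R\cap\ker z$ has height $d-1$. Moreover $R_{\mathfrak q}$ is regular, and $\ker z$ defines a maximal ideal of $R_{\mathfrak q}[t,T]$ lying over $\mathfrak q$. This gives (b).
\end{proof}

Next we carry out step (ii). Let $\mathcal I$ be the set of pairs $(i,a)\in\bZ\times\bZ^r$ with $0\leq i<q$ and $1\leq a_j\leq b$ for all $j$. It has $qb^r$ elements.

\begin{proposition}\label{PropAux}
Let $k$ and $z$ be as in Proposition \ref{PropArc}. There are an arc $z'$, a homogeneous element $g=\gamma T^\sigma\in S$ of degree $k$, and a polynomial
\[
f=\sum_{(i,a)\in\mathcal I}c_{i,a}\,g^i(yT)^a,\qquad c_{i,a}\in R[t],
\]
with the following properties.
\begin{itemize}
\item[(a)] $\nu_{z'}(g)<0$. Moreover $\nu_{z'}\geq0$ on homogeneous elements of degree less than $k$, and $\nu_{z'}\geq\nu_{z'}(g)$ on those of degree $k$.
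\item[(b)] $f$ vanishes to order $(n+1)q$ along $z'$.
\item[(c)] All the $c_{i,a}$ are divisible by $t$ except for one, $c_{i^*,a^*}$, whose constant term $c^*$ satisfies $v(c^*)\leq\delta q/2$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose $w\in\bZ_{>0}^r$ such that $e\mapsto w\cdot e$ is injective on $\{e\in\bN^r:|e|\leq qk\}$. Among the homogeneous elements of degree $k$ with least value of $\nu_z$, choose $g=\gamma T^\sigma$ with $w\cdot\sigma$ least. The exponent of $T$ in $g^i(yT)^a$ is $e(i,a)=i\sigma+a$. Because $rb<k$, these exponents are distinct and satisfy $|e(i,a)|\leq qk$. We order $\mathcal I$ by the value of $w\cdot e(i,a)$.

Let $(\cO,\mathfrak N)$ be the localization of $R[t,T]$ at $\ker z$, and put $J=\cO/\mathfrak N^{(n+1)q}$. The residue field of $\cO$ is $\kappa((t))$, and $J$ has length at most $((n+1)q)^n$. Consider the $R[t]$-linear map
\[
R[t]^{\mathcal I}\longrightarrow J,\qquad (c_{i,a})\longmapsto\sum c_{i,a}\,g^i(yT)^a,
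\]
with kernel $K$ and image $M$. Filter $M$ by the submodules $M\cap\mathfrak N^jJ$. The $j$-th graded piece is a finitely generated $\kappa[[t]]$-submodule of the $\kappa((t))$-vector space $\mathfrak N^j/\mathfrak N^{j+1}$. So it is free, of rank at most the dimension of that space. Writing $\overline K$ for the image of $K$ in $R^{\mathcal I}$ under $t\mapsto0$, we conclude that
\[
\length(R^{\mathcal I}/\overline K)=\length(M/tM)\leq\big((n+1)q\big)^n .
\]

Let $\mathfrak b_{i,a}\subseteq R$ consist of the $(i,a)$-coordinates of those elements of $\overline K$ whose coordinates at all larger indices vanish. Then
\[
\length(R^{\mathcal I}/\overline K)=\sum_{(i,a)\in\mathcal I}\length(R/\mathfrak b_{i,a}).
\]
The ideal $\mathfrak a=\{c\in R:v(c)>\delta q/2\}$ has colength at least $(\delta q/2)^d/d!$, since this already holds for $\mathfrak a\cap R_0\subseteq R_0$. By \eqref{EqnCount}, some $\mathfrak b_{i^*,a^*}$ is not contained in $\mathfrak a$. We thus obtain $f_1=\sum c'_{i,a}g^i(yT)^a$, vanishing to order $(n+1)q$ along $z$, such that the constant term $c^*$ of $c'_{i^*,a^*}$ is not in $\mathfrak a$ and $t$ divides $c'_{i,a}$ for all larger indices.

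It remains to deal with the smaller indices. For a large integer $L$, let $\phi$ be the substitution $t\mapsto t^L$, $T_j\mapsto t^{-w_j}T_j$, and put $f=t^{w\cdot e(i^*,a^*)}\phi(f_1)$. Its coefficients are
\[
c_{i,a}=t^{w\cdot(e(i^*,a^*)-e(i,a))}\,c'_{i,a}(t^L).
\]
For $L\gg0$ they lie in $R[t]$ and satisfy (c).

Let $\iota$ be the endomorphism $t\mapsto t^L$ of $\kappa((t))$. Define the arc $z'$ by $z'|_R=\iota\circ z|_R$ and $z'(T_j)=t^{w_j}\iota(z(T_j))$. Then $z'\circ\phi=\iota\circ z$, and (b) follows by applying $\phi$ and clearing powers of $t$. Finally, $\nu_{z'}=L\nu_z+w\cdot u$ on $S_uT^u$. By the choice of $g$, this gives (a) for $L\gg0$.
\end{proof}

Step (iii) completes the argument.

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Suppose that $S$ is not finitely generated. Take $k$, $g=\gamma T^\sigma$, $f$ and $z'$ from Propositions \ref{PropArc} and \ref{PropAux}, and write $z$ for $z'$ from now on. Expand
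\[
g^{q-i^*}f=\sum_eh_eT^e,\qquad h_e\in R[t].
\]
Each exponent that occurs has the form $e=m\sigma+a$, where
\begin{equation}\label{EqnTerms}
1\leq m\leq2q-1,\qquad 1\leq a_j\leq b,\qquad h_e\in\gamma^my^aR[t].
\end{equation}
In particular $e_j\leq q(2\sigma_j+1)$. So we may homogenize in each pair $(T_j,s_j)$ and define
\[
h=\sum_eh_e\,T^es^{q(2\sigma+\one)-e}\in A.
\]

Put $\mu=\gamma T^\sigma s^\sigma$. By Proposition \ref{PropAux}(c),
\[
h\equiv\mu^q\,(c^*y^{a^*})\,T^{a^*}s^{q\one-a^*}\pmod t,\qquad v(c^*y^{a^*})<\delta q .
\]
Proposition \ref{PropLower} provides $G\in\tau(h^{1/q})$ with $G\equiv\mu\pmod t$. Let
\[
\widetilde F=\sum_{0\leq u\leq2\sigma}F_u\,T^us^{2\sigma-u},\qquad F_u\in R[[t]],
\]
be the component of $G$ of degree $2\sigma_j$ in $(T_j,s_j)$ for every $j$. Put $F=\sum_uF_uT^u$. Then $F\equiv g\pmod t$. We will compute $z(F)$ in two ways.

\smallskip
\emph{First, $z(F)=0$.} Extend $z$ by $s_j\mapsto1$. Homogenizing the relation in Proposition \ref{PropAux}(b), we find $c,\ell_1,\dots,\ell_n\in A$, homogeneous in each pair $(T_j,s_j)$, with
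\[
z(c)\neq0,\qquad z(\ell_i)=0,\qquad ch\in(\ell_1,\dots,\ell_n)^{(n+1)q}.
\]
Lemma \ref{LemUpper}, with all weights $1$ and $\theta=n+1$, gives $cG\in(\ell_1,\dots,\ell_n)\widehat A$. Taking a homogeneous component gives $c\widetilde F\in(\ell_1,\dots,\ell_n)R[[t]][T,s]$. Hence $z(F)=0$.

\smallskip
\emph{Second, we constrain the coefficients $F_u$.} For $h$ and $G$, Corollary \ref{CorWeights} reads as follows. Let $Q$ be a height one prime, let $\lambda,\alpha,\beta$ be non-negative, and let $\theta\in\bQ$. Then
\begin{equation}\label{EqnTransfer}
\begin{aligned}
&\lambda\ord_Qh_e+\alpha\cdot e-\beta\cdot e\geq q\theta\quad\text{whenever }h_e\neq0\\
&\qquad\Longrightarrow\quad\lambda(\ord_QF_u+1)+\alpha\cdot(u+\one)-\beta\cdot u\geq\theta\quad\text{whenever }F_u\neq0 .
\end{aligned}
\end{equation}
Fix $u$ with $F_u\neq0$. We apply \eqref{EqnTransfer} four times, using \eqref{EqnTerms} and $rb<q\leq k$.

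\begin{itemize}
\item[(1)] \emph{$F_u\in S_u[[t]]$.} Since $y_j\in Q_j^{(2)}$, we have $\ord_{Q_j}h_e-e_j\geq1$. Hence $\ord_{Q_j}F_u+1-u_j\geq1/q$, and so $\ord_{Q_j}F_u\geq u_j$.

\item[(2)] \emph{$|u|<2k$.} We have $|e|\leq(2q-1)k+rb$. Hence $|u|\leq2k-(k-rb)/q$.

\item[(3)] \emph{If $|u|>k$, then $u_j\geq\sigma_j$ for all $j$.} We may assume $\sigma_j>0$. We have $ke_j-\sigma_j|e|=ka_j-\sigma_j|a|\geq-\sigma_jrb$. Hence
\[
k(u_j+1)\geq\sigma_j(|u|-rb/q)>k\sigma_j .
\]

\item[(4)] \emph{If $|u|>k$, then $F_u\in\gamma S_{u-\sigma}[[t]]$.} Let $Q$ be any height one prime. Put $\chi(e)=e_j$ if $Q=Q_j$, and $\chi=0$ if $Q$ is none of the $Q_j$. Let $\rho=\ord_Q\gamma-\chi(\sigma)\geq0$. We must show that $\ord_QF_u\geq\chi(u)+\rho$. If $\rho=0$, this is (1). If $\rho>0$, we use
\[
\ord_Qh_e\geq\chi(e)+m\rho\geq\chi(e)+\frac{\rho}{k}(|e|-rb).
\]
It yields $\ord_QF_u+1\geq\chi(u)+\frac{\rho}{k}(|u|-rb/q)>\chi(u)+\rho$, as required.
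\end{itemize}

Since $F\equiv g\pmod t$, statements (1)--(4) allow us to write
\[
F=g+t\sum_{|u|\leq k}H_uT^u+t\,g\sum_{0<|u|<k}H'_uT^u,\qquad H_u,H'_u\in S_u[[t]].
\]
By Proposition \ref{PropAux}(a), we have $\nu_z(H_uT^u)\geq\nu_z(g)$ and $\nu_z(H'_uT^u)\geq0$ for all the terms that appear. Therefore $\nu_z(F)=\nu_z(g)<0$. This contradicts $z(F)=0$.
\end{proof}

\section{Further remarks and questions}

\begin{remark}[Examples]
BCM-regularity can be checked by inversion of adjunction. Let $R$ be a complete normal local domain, with $K_R+\Delta$ $\bQ$-Cartier of index prime to $p$. Let $\pi\in\fm$ be such that $R/\pi$ is normal and $V(\pi)$ is not a component of $\Delta$. If the restricted pair on $R/\pi$ is BCM-regular, so is $(R,\Delta)$. For $F$-finite pairs of characteristic $p$, BCM-regularity is strong $F$-regularity. See \cite[Section 6]{MS21} and \cite{MST22}.

For instance, let $X$ be smooth and projective over the Witt vectors of a perfect field, with special fiber a globally $F$-regular Fano variety. The anti-canonical ring of $X$ reduces modulo $p$ to that of the special fiber, which is Gorenstein and strongly $F$-regular \cite{SS10}. So Corollary \ref{CorGlobal} applies to $X$, whatever its dimension.
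\end{remark}

\begin{remark}[Characteristic zero]
Let $(Z,\Delta)$ be an affine klt pair over $\mathbb C$ and $D$ a Weil divisor. Spread these out over a smooth $\bZ$-algebra. After shrinking the base, the index of $K_Z+\Delta$ is invertible and the closed fibers are strongly $F$-regular pairs \cite{Tak04}. By the previous remark, the total space is BCM-regular at its closed points. Corollary \ref{CorFlips}, followed by base change to $\mathbb C$, shows that $\bigoplus_m\cO_Z(mD)$ is finitely generated. This recovers the existence of klt flips \cite{BCHM10} without running a minimal model program in lower dimension.
\end{remark}

The algebraically closed residue field was used to make $R[t]\to\kappa[[t]]$ surjective. Without it, the length count in Proposition \ref{PropAux} would depend on the arc.

\begin{question}
Does Corollary \ref{CorMain} hold in mixed characteristic when the residue field is imperfect?
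\end{question}

Theorem \ref{ThmMain} only asks for splittings of $R\to R^+$. Other big Cohen--Macaulay algebras were needed solely to obtain the constant $\delta$.

\begin{question}
Suppose that \eqref{EqnBCM} is injective for $B=R^+$. Is $R$ uniformly $+$-regular?
\end{question}

\end{document}
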